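\documentclass[a4paper,11pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{times}
\usepackage[a4paper,margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\seg}{\mathtt{segment}}
\newcommand{\col}{\mathtt{color}}
\newcommand{\inw}{\mathrm{in}}
\newcommand{\bwname}{\textsc{Bandwidth}}
\newcommand{\distname}{\textsc{Distortion}}
\newcommand{\subexp}{2^{O(n(\log\log n)^2/\log n)}}

\title{Bandwidth in $4^{n+o(n)}$ Time and Polynomial Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that solves \bwname{} on $n$-vertex graphs in $4^{n+o(n)}$ time and polynomial space. The best earlier bounds, both due to Cygan and Pilipczuk, were $O(9.363^n)$ in polynomial space and $O(4.383^n)$ in exponential space. The algorithm writes the number of orderings of bandwidth at most $b$ as a signed sum of fewer than $4^n$ terms. Each term involves the edges of one spanning tree only, and we evaluate it in subexponential time. As a by-product, the bandwidth of a tree can be computed in $2^{o(n)}$ time. By a different argument we also lower the polynomial-space bound for \distname{} from $O(9.363^n)$ to $O(7.874^n)$.
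\end{abstract}

\section{Introduction}\label{s:intro}

\bwname{} and \distname{} both ask for an arrangement of the vertices of a graph on a line in which all edges are short. The usual $O^*(2^n)$ dynamic programming over vertex subsets is not known to apply to either of them, and this has made them test cases for exact exponential algorithms.

Let $G=(V,E)$ be a graph with $n$ vertices. An \emph{ordering} is a bijection $\pi:V\to\{1,\ldots,n\}$. It is a \emph{$b$-ordering} if $|\pi(u)-\pi(v)|\le b$ for all $uv\in E$. In \bwname{} we are given $G$ and $b$, and we have to decide whether a $b$-ordering exists.

Let $d_G$ be the shortest-path metric of $G$. In \distname{} we are given $G$ and a number $d$, and we have to decide whether some $\pi:V\to\R$ satisfies $d_G(u,v)\le|\pi(u)-\pi(v)|\le d\cdot d_G(u,v)$ for all $u,v\in V$.

Feige and Kilian \cite{feige} solved \bwname{} in $O^*(10^n)$ time and polynomial space. Using exponential space, Cygan and Pilipczuk reduced the time to $O^*(5^n)$ \cite{cp5}, then to $O(4.83^n)$ \cite{cp483} and finally to $O(4.383^n)$ \cite{cp438}. Fomin, Lokshtanov and Saurabh \cite{fls} gave a $5^{n+o(n)}$ algorithm for \distname{}. In \cite{cp}, which is the work closest to ours, Cygan and Pilipczuk improved this to $O(4.383^n)$ and solved both problems in $O(9.363^n)$ time and polynomial space. These are still the best classical bounds reported in the recent accounts \cite{cln,senge}. Faster quantum algorithms are given in \cite{ambainis,senge}. For \bwname{} on graphs of bounded treewidth, and in particular on trees, $O^*(2^n)$ time is known \cite{afs,cp438}.

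Our main result is an algorithm for \bwname{} that takes $4^{n+o(n)}$ time and polynomial space (Theorem~\ref{thm:main}). It is thus faster than the earlier classical algorithms even when they are allowed exponential space. Those algorithms enumerate approximate positions of the vertices. We use cancellation instead. The maps $V\to\R$ under which all edges are short form a polytope, and after a perturbation its vertices correspond to fewer than $4^n$ spanning trees of $G$. The Lawrence--Varchenko formula \cite{lawrence,varchenko} expresses the polytope as a signed sum of cones, one for each of these trees. The formula and the bound on the number of vertices are known facts of polyhedral combinatorics. Our contribution is to apply them to orderings, and to show that the orderings in a single cone can be counted in $2^{o(n)}$ time when $b$ is large (Theorem~\ref{thm:tree}). Small values of $b$ are easy. The same counting procedure computes the bandwidth of a tree in $2^{o(n)}$ time (Corollary~\ref{cor:trees}), for which we know of no earlier subexponential algorithm.

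For \distname{} we obtain $O(7.874^n)$ time and polynomial space (Theorem~\ref{thm:dist}). Here we keep the framework of \cite{cp} and speed up its innermost step, adapting an idea that Kozma and Tan \cite{kt} used to count linear extensions.

Two natural goals remain out of our reach. We do not obtain $O^*(2^n)$ time for \bwname{}, and we do not improve the exponential-space bound for \distname{}.

Section~\ref{s:trees} develops the signed decomposition. Section~\ref{s:bw} turns it into the algorithm for \bwname{}, with the counting procedure for a single tree deferred to Appendix~\ref{a:tree}. Section~\ref{s:dist} treats \distname{}.

Throughout the paper $G$ is connected and $n$ is larger than a suitable constant. This loses nothing, as \bwname{} can be solved on each component separately and a disconnected graph has no embedding of finite distortion. Logarithms are binary, and $[\Phi]$ is $1$ if $\Phi$ holds and $0$ otherwise. Statements marked with $\clubsuit$ are proved in Appendix~\ref{a:proofs}.

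\section{Tight trees}\label{s:trees}

In this section we replace the constraints of all edges of $G$ by a signed sum of constraints on spanning trees. Fix an integer $b\ge1$ and a root $\rho\in V$. Replace each edge by two opposite \emph{arcs}, number the arcs $a_1,\ldots,a_{2|E|}$, and put $\ell(a_i)=b+2^{-i}$. Define
\[
P=\{x\in\R^V:\ x(\rho)=0\ \text{ and }\ x(v)-x(u)\le \ell(u,v)\text{ for every arc }(u,v)\}.
\]
The set $P$ is bounded because $G$ is connected. The point $0$ satisfies all inequalities strictly, so $P$ is a polytope of dimension $n-1$. An integer vector $x$ with $x(\rho)=0$ lies in $P$ iff $|x(u)-x(v)|\le b$ for all $uv\in E$. An arc is \emph{tight} at $x$ if its inequality holds with equality. We write $\xi(x)=\sum_{v\in V}x(v)$.

\begin{definition}
Let $T$ be a set of $n-1$ arcs that forms a spanning tree when directions are ignored. Let $z_T$ be the unique vector with $z_T(\rho)=0$ at which all arcs of $T$ are tight. We call $T$ a \emph{tight tree} if $z_T\in P$. We root $T$ at $\rho$ and denote the parent of $v$ by $p(v)$. An arc of $T$ is \emph{outward} if it has the form $(p(v),v)$ and \emph{inward} otherwise. The set of inward arcs is denoted by $\inw(T)$.
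\end{definition}

\begin{lemma}\label{lem:simple}
The map $T\mapsto z_T$ is a bijection from the tight trees to the vertices of $P$. Moreover, the following hold for every tight tree $T$.
\begin{enumerate}
\item The faces of $P$ containing $z_T$ correspond to the subsets $J\subseteq T$. The face $F(T,J)$ has dimension $|J|$, and the arcs tight on all of it are exactly those of $T\setminus J$.
\item As we leave $z_T$ along the edge $F(T,\{a\})$ of $P$, the function $\xi$ strictly increases if $a$ is inward and strictly decreases if $a$ is outward.
\end{enumerate}
\end{lemma}

\begin{proof}
Two opposite arcs cannot both be tight, as $\ell$ is positive. If the arcs tight at some point contained an undirected cycle, then a signed sum of their values $\ell(a)$ would be zero. But such a sum is an integer plus a nonempty signed sum of distinct numbers $2^{-i}$, and the latter is nonzero and has absolute value less than $1$. So the tight arcs always form a forest, and their equations are linearly independent. Hence exactly $n-1$ arcs are tight at each vertex of $P$, and they form a spanning tree. This gives the bijection. It also shows that the cone of $P$ at each vertex is simplicial, which gives the first item.

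Along $F(T,\{a\})$ all arcs of $T$ other than $a$ stay tight. So the coordinates in the subtree below $a$ change by a common amount and the others do not change. For $a$ to become slack, this amount must be positive if $a$ is inward and negative if $a$ is outward.
\end{proof}

The next bound is known for all polytopes defined by difference constraints, and it is sharp in that class \cite{jk}. The proof by degree sequences follows Postnikov \cite[Section 12]{postnikov}.

\begin{lemma}\label{lem:count}
There are at most $\binom{2n-2}{n-1}<4^n$ tight trees.
\end{lemma}

\begin{proof}
The in-degrees in a tight tree are $n$ nonnegative integers with sum $n-1$, and there are $\binom{2n-2}{n-1}$ such sequences. We show that distinct tight trees $T$ and $T'$ have distinct sequences.

The function $\delta=z_T-z_{T'}$ is nonzero and vanishes at $\rho$. Hence the set $S$ on which it attains its maximum is a nonempty proper subset of $V$. An arc $(u,v)\in T$ is tight at $z_T$ and satisfied by $z_{T'}$, so $\delta(v)\ge\delta(u)$. Thus an arc of $T$ that ends outside $S$ also starts outside $S$. There are at most $n-|S|-1$ such arcs, so at least $|S|$ arcs of $T$ end in $S$. Symmetrically, $\delta(v)\le\delta(u)$ for $(u,v)\in T'$. So an arc of $T'$ that ends in $S$ also starts in $S$, and there are at most $|S|-1$ such arcs. The in-degrees of $T$ and $T'$ therefore have different sums over $S$.
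\end{proof}

\begin{lemma}[$\clubsuit$]\label{lem:list}
The tight trees can be listed without repetition in $O^*(4^n)$ time and polynomial space.
\end{lemma}

\begin{definition}
A function $\pi:V\to\Z$ \emph{fits} a tight tree $T$ if for every $v\ne\rho$
\[
\pi(v)-\pi(p(v))\le
\begin{cases}
b&\text{if the arc between $v$ and $p(v)$ is outward,}\\
-b-1&\text{if it is inward.}
\end{cases}
\]
\end{definition}

The following identity is the Lawrence--Varchenko formula for $P$ and $\xi$. We include its standard derivation from the Brianchon--Gram theorem (see \cite{br}). That theorem states that the indicator function of a polytope equals $\sum_F(-1)^{\dim F}\,\mathbf 1_{K_F}$. The sum is over all nonempty faces, including the polytope itself, and $K_F$ is the cone defined by the inequalities that are tight on all of $F$.

\begin{theorem}\label{thm:identity}
For every $\pi:V\to\Z$,
\[
\bigl[\,|\pi(u)-\pi(v)|\le b\text{ for all }uv\in E\,\bigr]=\sum_{T\text{ tight}}(-1)^{|\inw(T)|}\,[\pi\text{ fits }T].
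\]
\end{theorem}

\begin{proof}
Both sides are invariant under translation, so let $\pi(\rho)=0$. The left side is then $[\pi\in P]$. For an arc $a=(u,v)$ put $h_a=[\pi(v)-\pi(u)\le\ell(a)]=[\pi(v)-\pi(u)\le b]$.

By Lemma~\ref{lem:simple}, $\xi$ is not constant on any edge of $P$. So on every face it is minimized at a unique vertex. The vertex $z_T$ is the minimizer on $F(T,J)$ iff $\xi$ increases along all edges of this face at $z_T$, that is, iff $J\subseteq\inw(T)$. Grouping the faces in the Brianchon--Gram theorem by their minimizers gives
\[
[\pi\in P]=\sum_T\ \sum_{J\subseteq\inw(T)}(-1)^{|J|}\prod_{a\in T\setminus J}h_a
=\sum_T\ \prod_{a\in T\setminus\inw(T)}h_a\prod_{a\in\inw(T)}(h_a-1).
\]
For an inward arc $a=(v,p(v))$ we have $h_a-1=-[\pi(v)-\pi(p(v))\le-b-1]$. So the term of $T$ equals $(-1)^{|\inw(T)|}[\pi\text{ fits }T]$.
\end{proof}

\section{Polynomial-space algorithm for \bwname}\label{s:bw}

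In this section the input is a connected graph $G$ and an integer $b$ with $1\le b<n$. We compute the exact number of $b$-orderings of $G$.

\subsection{Preliminaries}\label{s:prelim}

We use the coordinates introduced in \cite{cp5}. For a position $i\ge1$ let
\[
\seg(i)=\lceil i/(b+1)\rceil,\qquad \col(i)=i-(b+1)(\seg(i)-1).
\]
Thus a \emph{segment} consists of $b+1$ consecutive positions, and the \emph{color} is the place of a position within its segment. The \emph{color order} sorts positions by color and breaks ties by segment. The following observation from \cite{cp5} is immediate.

\begin{lemma}\label{lem:color}
Positions $i<i'$ satisfy $i'-i\le b$ iff either they lie in the same segment, or $\seg(i')=\seg(i)+1$ and $i'$ precedes $i$ in the color order.
\end{lemma}

\subsection{Small bandwidth and trees}

When $b$ is small, a few consecutive positions separate the graph. This is the basis of Saxe's algorithm \cite{saxe}, of which we need a counting version that runs in polynomial space.

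\begin{lemma}[$\clubsuit$]\label{lem:small}
The $b$-orderings of a connected graph can be counted in $n^{O(b\log n)}$ time and polynomial space.
\end{lemma}

When $b$ is large we use the next theorem, which is proved in Appendix~\ref{a:tree}. We call the intervals $(-\infty,-b-1]$, $[-b,b]$ and $[b+1,\infty)$ the three \emph{ranges}.

\begin{theorem}\label{thm:tree}
Let $T$ be a rooted tree with $n$ vertices and let $n/\log^3n\le b<n$. For every non-root vertex $v$, let $R_v$ be a union of ranges. Then the orderings $\pi$ that satisfy $\pi(v)-\pi(p(v))\in R_v$ for all non-root $v$ can be counted in $\subexp$ time and polynomial space.
\end{theorem}

\begin{corollary}\label{cor:trees}
\bwname{} on trees can be solved in $\subexp$ time and polynomial space.
\end{corollary}

\begin{proof}
If $b<n/\log^3n$, use Lemma~\ref{lem:small}. Otherwise use Theorem~\ref{thm:tree} with $R_v=[-b,b]$ for all $v$.
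\end{proof}

\subsection{The $4^{n+o(n)}$-time and polynomial-space algorithm}

The algorithm has three steps.
\begin{enumerate}
\item If $b<n/\log^3n$, return the number computed by Lemma~\ref{lem:small}.
\item Otherwise list the tight trees by Lemma~\ref{lem:list}. For each tree $T$, compute the number $N(T)$ of orderings that fit $T$ by Theorem~\ref{thm:tree}. Here $R_v=(-\infty,-b-1]$ for an inward arc and $R_v=(-\infty,-b-1]\cup[-b,b]$ for an outward arc.
\item Return $\sum_T(-1)^{|\inw(T)|}N(T)$.
\end{enumerate}

\begin{theorem}\label{thm:main}
The $b$-orderings of a connected graph can be counted in $4^n\cdot\subexp$ time and polynomial space. In particular, \bwname{} can be solved in $4^{n+o(n)}$ time and polynomial space, and a $b$-ordering can be found within the same bounds if one exists.
\end{theorem}

\begin{proof}
Step 1 takes $2^{O(n/\log n)}$ time. Summing the identity of Theorem~\ref{thm:identity} over all orderings $\pi$ shows that step 3 returns the number of $b$-orderings. The time bound follows from Lemmas~\ref{lem:count} and~\ref{lem:list} and Theorem~\ref{thm:tree}. The trees are processed one at a time, and the running sum has $O(n\log n)$ bits.

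To find an ordering, go through the non-edges of $G$ and add each one whose addition leaves the answer positive. The final graph is edge-maximal among graphs with a $b$-ordering, so it is the $b$-th power of a path. Any proper interval ordering of it is a $b$-ordering, and such an ordering can be computed in polynomial time.
\end{proof}

\section{Algorithm for \distname}\label{s:dist}

Theorem~\ref{thm:tree} treats isomorphic parts of a tree as interchangeable. This is not possible for \distname{}, where the gap between two consecutive vertices depends on which vertices they are. We therefore return to the method of \cite{cp}.

It is enough to consider integer positions and integers $d\le2n$; see \cite[Lemma 4.2]{cp} and the discussion after it. For $Y\subseteq V$, call $\pi:Y\to\Z$ \emph{valid} if $|\pi(u)-\pi(v)|\ge d_G(u,v)$ for all $u,v\in Y$, and $|\pi(u)-\pi(v)|\le d$ for all edges $uv$ of $G[Y]$. We look for a valid map on $V$.

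Segments, colors and the color order are as in Section~\ref{s:prelim}, with $d$ in place of $b$. As $G$ is connected, a translate of a valid map on $V$ meets exactly the first $r$ segments for some $r\le n$. So we only consider positions in the first $n$ segments. We will often use the following consequence of the triangle inequality.
\begin{quote}
$(*)$\quad If $\pi(u)<\pi(z)<\pi(v)$ and the lower bound $d_G$ holds for the pairs $u,z$ and $z,v$, then it holds for the pair $u,v$.
\end{quote}

\begin{definition}[\cite{cp}]\label{def:pbf}
Let $H$ be a graph, $A\subseteq V(H)$ and $f:A\to\Z$. A \emph{bucket extension} of $(A,f)$ is a function $\bar f:V(H)\to\Z$ that extends $f$ and satisfies, for every edge $uv$, both $|\bar f(u)-\bar f(v)|\le1$ and, if $u\in A$ and $v\notin A$, also $\bar f(u)\ge\bar f(v)$. If one exists, $(A,f)$ is a \emph{partial bucket function}.
\end{definition}

\begin{theorem}[{\cite[Lemma 2.5 and Theorem 2.7]{cp}}]\label{thm:cp}
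Let $H$ be a connected graph with $m$ vertices, and allow only bucket extensions with values in $\{1,\ldots,N\}$. Then there are $O(N\cdot4.383^m)$ partial bucket functions $(A,f)$ and at most $2N\cdot5^{m-1}$ triples $(A,f,\bar f)$.
\end{theorem}

For fixed $A$, the conditions on $\bar f$ are difference constraints. So we can test in polynomial time whether a partial assignment of values can be completed. By backtracking, we can list all partial bucket functions, and all extensions of a given one, with polynomial delay, in polynomial space and without repetition.

The next lemma replaces the $4^{|Y|}$ recursion of \cite{cp}. We apply divide and conquer \cite{savitch,gs} to at most half of the vertices and inclusion--exclusion \cite{karp} to the rest. Kozma and Tan \cite{kt} divide the work in this way for posets, with a largest antichain as the second part, and they reach the same base $\sqrt8$.

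\begin{lemma}\label{lem:place}
Let $Y\subseteq V$ and fix $r$ consecutive segments. Suppose that each $v\in Y$ has a list $\Lambda(v)$ of positions in one of these segments, numbered $f(v)$. In $8^{|Y|/2}n^{O(r\log n)}$ time and polynomial space we can decide whether there are positions $\pi(v)\in\Lambda(v)$ such that
\begin{enumerate}
\item[(a)] $|\pi(u)-\pi(v)|\ge d_G(u,v)$ whenever $f(u)=f(v)$, and
\item[(b)] $\pi(v)$ precedes $\pi(u)$ in the color order whenever $uv\in E$ and $f(v)=f(u)+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Split $Y$ according to the parity of $f$ into sets $C$ and $D$ with $|C|\le|D|$. Every edge in (b) joins $C$ to $D$. A \emph{word} writes at most one vertex of $Y$ at each position, subject to the following rules:
\begin{itemize}
\item a vertex $v$ is written only at positions of $\Lambda(v)$;
\item every vertex of $C$ is written exactly once;
\item consecutive entries $u,v$ within a segment are at distance at least $d_G(u,v)$;
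\item (b) holds for all occurrences.
\end{itemize}
A solution $\pi$ is a word containing all of $D$. Conversely, keeping one occurrence of each vertex in such a word gives a solution, by $(*)$. For $S\subseteq D$ let $W(S)$ be the number of words that use only vertices of $C\cup S$. The number of words containing all of $D$ is $\sum_S(-1)^{|D\setminus S|}W(S)$. As $2^{|D|}4^{|C|}\le8^{|Y|/2}$, it suffices to compute each $W(S)$ in $4^{|C|}n^{O(r\log n)}$ time.

We write a word position by position, in the color order. A \emph{state} consists of the number of positions processed, the set $A\subseteq C$ of vertices written so far, and the last entry of each segment together with its position. Each $A$ occurs in $n^{O(r)}$ states. Whether a step is legal depends only on the current state. In particular, (b) says that when $v\in S$ is written, all its neighbors in segment $f(v)+1$ are in $A$ and none of its neighbors in segment $f(v)-1$ is. So $W(S)$ is the number of paths from the initial state to the states in which all positions are processed and $A=C$.

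We count the paths between two given states recursively. Let $m$ be the number of vertices of $C$ written between them. If $m=0$, we sum over the state in the middle of the path, and this recursion takes $n^{O(r\log n)}$ time. If $m\ge1$, we sum over the step at which the $\lceil m/2\rceil$-th of these vertices is written. There are $2^mn^{O(r)}$ candidates for this step, and each leaves two subproblems with at most $m/2$ vertices. The total time is $2^{m+m/2+\cdots}\,n^{O(r\log n)}\le4^mn^{O(r\log n)}$, and the recursion has depth $O(\log n)$.
\end{proof}

As in \cite{fls,cp}, we solve a more general problem. An \emph{extended instance} consists of disjoint sets $X,Z\subseteq V$, a union $I$ of $r$ consecutive segments, and a valid map on $Z$ that avoids $I$. We require that every neighbor of a vertex of $X$ lies in $X\cup Z$. The question is whether the map extends to a valid map on $X\cup Z$ that sends $X$ into $I$.

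\begin{lemma}\label{lem:ext}
An extended instance can be solved in $7.8734^{|X|}\,n^{O(r\log n+|Z|)}$ time and polynomial space.
\end{lemma}

\begin{proof}
Let $\alpha=0.5633$ and $H=G[X\cup Z]$. To guess means to try all possibilities.
\begin{enumerate}
\item Guess a prefix of the color order. Call its positions \emph{early} and the others \emph{late}. This cuts each segment of $I$ into two intervals, which we call \emph{blocks}.
\item For each block, guess either that it stays empty, or its rightmost vertex and the position of that vertex. Move the guessed vertices from $X$ to $Z$, obtaining $X'$ and $Z'$. Discard the guess unless the map on $Z'$ is valid.
\item For $v\in X'$, let $\Lambda(v)$ consist of the positions $i\in I$ such that adding $v\mapsto i$ to the map on $Z'$ keeps it valid, and the block of $i$ has a guessed vertex to the right of $i$.
\item List the partial bucket functions $(A,f)$ of $H$ with $|A\cap X|=\lfloor\alpha|X|\rfloor$, allowing values in $\{1,\ldots,n\}$. For each, apply Lemma~\ref{lem:place} to $X'\cap A$, where the list of $v$ consists of the early positions of $\Lambda(v)$ in segment $f(v)$.
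\item If this succeeds, list the bucket extensions $\bar f$ of $(A,f)$. For each, apply Lemma~\ref{lem:place} to $X'\setminus A$, where the list of $v$ consists of the late positions of $\Lambda(v)$ in segment $\bar f(v)$. Accept if this succeeds as well.
\end{enumerate}

Suppose that a solution $\pi$ exists. Choose the prefix so that exactly $\lfloor\alpha|X|\rfloor$ vertices of $X$ are early, and make the guesses of step 2 according to $\pi$. Let $A$ be the set of early vertices of $H$, let $\bar f=\seg\circ\pi$, and let $f=\bar f|_A$. By Lemma~\ref{lem:color}, $\bar f$ is a bucket extension of $(A,f)$, and both applications of Lemma~\ref{lem:place} succeed.

Conversely, suppose that the algorithm accepts, and combine the two placements with the map on $Z'$. Pairs with a vertex in $Z'$ satisfy all conditions by steps 2 and 3. Two vertices of $X'$ in the same block satisfy the lower bound by (a). Two vertices of $X'$ in different blocks are separated by the guessed vertex of the left block, so $(*)$ applies. Finally, consider an edge $uv$ of $G[X']$ whose ends are in different segments, say $\bar f(v)=\bar f(u)+1$. If both ends or neither end lie in $A$, then $v$ precedes $u$ in the color order by (b). Otherwise Definition~\ref{def:pbf} forces $v\in A$ and $u\notin A$, so $v$ is early and $u$ is late. In both cases the edge has length at most $d$ by Lemma~\ref{lem:color}.

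Steps 1 and 2 make $n^{O(r)}$ guesses. As $G$ is connected, $H$ has at most $\max(1,|Z|)$ components, and we apply Theorem~\ref{thm:cp} to each of them. Up to a factor $n^{O(r\log n+|Z|)}$, steps 4 and 5 then take time
\[
\bigl(4.383\cdot8^{\alpha/2}\bigr)^{|X|}+\bigl(5\cdot8^{(1-\alpha)/2}\bigr)^{|X|}.
\]
Both bases are less than $7.8734$.
\end{proof}

\begin{theorem}\label{thm:dist}
\distname{} can be solved in $O(7.874^n)$ time and polynomial space.
\end{theorem}

\begin{proof}
We reduce the number of segments by the separator argument of \cite{fls,cp}. Guess the number of segments that a solution meets, and start from the extended instance with $X=V$ and $Z=\emptyset$. An instance with at most $\sqrt n$ segments is solved by Lemma~\ref{lem:ext}.

In an instance with more segments, guess two consecutive segments in the middle third of $I$. Also guess between $1$ and $7\sqrt n$ vertices of $X$ and their positions in these two segments. Move them to $Z$, and discard the guess unless the map on $Z$ is valid. Every component of the remaining graph $G[X]$ has a neighbor in $Z$; pick one. Send the component to the part of $I$ left of the two segments if this neighbor lies in the first of them or further left. Otherwise send it to the part on the right. Accept if for some guess both resulting instances are accepted.

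No edge joins the two sides, and a guessed vertex lies between them. So by $(*)$, solutions of the two instances combine into a solution of the original one.

For the converse, fix a valid map on $V$ that meets all the initial segments, and make every guess according to it. If $I$ has $r>\sqrt n$ segments, its middle third contains at least $r/7$ disjoint pairs of consecutive segments. One of these pairs holds at most $7\sqrt n$ vertices, and it holds at least one. An edge joins only equal or consecutive segments. Hence every remaining component lies on one side of the pair, and our rule picks that side.

The recursion has depth $O(\log n)$, and each call makes $n^{O(\sqrt n)}$ guesses. In particular $|Z|=O(\sqrt n\log n)$ at all times. The total time is $7.8734^n\,n^{O(\sqrt n\log n)}=O(7.874^n)$, and the space is polynomial.
\end{proof}

\appendix

\section{Counting orderings of a tree}\label{a:tree}

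In this section we prove Theorem~\ref{thm:tree}. We divide the positions into slices that are small enough for brute force. We then distribute the vertices among the slices in such a way that a slice passes only small subtrees to other slices. Of these subtrees it suffices to know how many there are of each isomorphism type. Counting small components by their type is a known source of subexponential algorithms; see \cite{bnz}.

Put
\[
B=b+1,\qquad q=\lceil\log^2n\rceil,\qquad K=\Bigl\lfloor\frac{\log n}{14\log\log n}\Bigr\rfloor .
\]
The positions $1,\ldots,n$ meet $\lceil n/B\rceil\le2n/B\le2\log^3n$ segments. As $q\le B$, we can split the colors into $q$ intervals, each of size at most $2B/q$. The $j$-th \emph{slice} is the set of positions in $\{1,\ldots,n\}$ whose color lies in the $j$-th interval. It has at most $4n/q$ elements. A \emph{cell} is a nonempty intersection of a slice and a segment. The number of cells is $Q=O(\log^5n)$.

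\begin{lemma}\label{lem:cells}
If cells $\gamma$ and $\gamma'$ lie in different slices, then all differences $i-i'$ with $i\in\gamma$ and $i'\in\gamma'$ lie in the same range.
\end{lemma}

\begin{proof}
We have $i-i'=B(\seg(i)-\seg(i'))+(\col(i)-\col(i'))$. The first term is fixed. The second is nonzero, has a fixed sign, and has absolute value less than $B$. So all the differences lie strictly between the same two consecutive multiples of $B$.
\end{proof}

\begin{definition}
A \emph{sketch} is a map $\varphi$ from $V(T)$ to the cells. An edge of $T$ is \emph{internal} if $\varphi$ sends its ends to the same slice, and \emph{crossing} otherwise. A \emph{cluster} is a connected component of the forest of internal edges, and its \emph{top} is its vertex closest to the root.
\end{definition}

By Lemma~\ref{lem:cells}, the sketch alone decides whether the constraint of a crossing edge is satisfied. Call $\varphi$ \emph{good} if all these constraints are satisfied. Let $w_j(\varphi)$ be the number of bijections from the vertices sent to slice $j$ onto the positions of slice $j$ that put every vertex in its cell and satisfy the constraints of the internal edges. The number that we have to compute is
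\begin{equation}\label{eq:sum}
\sum_{\varphi\text{ good}}\ \prod_{j=1}^q w_j(\varphi).
\end{equation}

We fix a set $M$ of \emph{marked} vertices as follows. While possible, take a deepest vertex whose remaining subtree has at least $K$ vertices, mark it, and remove that subtree. At the end, mark the root. Then $|M|\le n/K+1$, and every component of $T-M$ has fewer than $K$ vertices.

\begin{definition}
The \emph{frame} of a sketch $\varphi$ is the pair $(H,\psi)$, where $H$ is the set of tops of the clusters that contain a marked vertex, and $\psi$ is the restriction of $\varphi$ to $H$ and the parents of the vertices of $H$.
\end{definition}

We compute \eqref{eq:sum} separately for each frame. Since $|H|\le|M|$, the number of candidates $(H,\psi)$ is at most
\begin{equation}\label{eq:frames}
\sum_{i\le|M|}\binom ni\,Q^{2|M|}=2^{O((n/K)\log(KQ))}=\subexp .
\end{equation}

Fix a candidate. Deleting the edges between the vertices of $H$ and their parents splits $T$ into \emph{pieces}. We discard the candidate unless all of the following hold:
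\begin{itemize}
\item the root is in $H$;
\item under $\psi$, every deleted edge is crossing and its constraint is satisfied;
\item every piece contains a marked vertex.
\end{itemize}
Each piece now contains exactly one vertex $h\in H$. The \emph{home} of the piece is the slice containing $\psi(h)$. Its \emph{spine} is the union of the paths from its marked vertices to $h$.

\begin{lemma}\label{lem:frame}
The frame of a good sketch is never discarded. If $(H,\psi)$ is not discarded, then a sketch has frame $(H,\psi)$ iff it extends $\psi$ and sends the spine of every piece into the home of that piece.
\end{lemma}

\begin{proof}
Let $\varphi$ have frame $(H,\psi)$. The root is marked, so it is in $H$. The edge above a top is crossing, and its constraint is satisfied if $\varphi$ is good. Hence no cluster contains a deleted edge, and the cluster of each $h\in H$ lies in the piece of $h$. So every piece contains a marked vertex. Moreover, each marked vertex lies in the cluster of the vertex $h$ of its own piece, so the whole spine lies in that cluster.

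Conversely, let $\varphi$ extend $\psi$ and send each spine into its home. Then each spine lies in one cluster. The top of this cluster is the vertex $h$ of the piece, because $h$ is the root or the edge above it is crossing. Every spine contains a marked vertex, and every marked vertex is on a spine. So the frame of $\varphi$ is $(H,\psi)$.
\end{proof}

Let $U_j$ be the union of the pieces whose home is slice $j$. Call a map $\varphi_j$ from $U_j$ to the cells \emph{admissible} if it agrees with $\psi$, sends the spines in $U_j$ into slice $j$, and satisfies the constraints of the crossing edges of $T[U_j]$. An edge between two different sets $U_j$ is a deleted edge, so $\psi$ makes it crossing and satisfies it. By Lemma~\ref{lem:frame}, the good sketches with frame $(H,\psi)$ are therefore exactly the unions of admissible maps $\varphi_1,\ldots,\varphi_q$, chosen independently. Each cluster lies within one set $U_j$.

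A cluster in $U_j$ is \emph{exported} if it is sent to a slice other than $j$. An exported cluster avoids the spines. So it contains no marked vertex and has fewer than $K$ vertices. Rename its vertices $1,2,\ldots$ in some fixed order. Its \emph{type} records the cell of each vertex and, for each vertex $v$ other than the top, its parent and the set $R_v$. Since $8KQ\le\log^6n$ for large $n$, the number of types is
\[
\theta\le K(8KQ)^K\le Kn^{3/7}\le\sqrt n .
\]
The \emph{export vector} $e_j\in\{0,\ldots,n\}^\theta$ of $\varphi_j$ counts its exported clusters of each type. The \emph{home part} $\chi_j$ of $\varphi_j$ is its restriction to the vertices that it sends to slice $j$.

The vertices that a sketch sends to slice $j$ are those in the domain of $\chi_j$ and those in the clusters exported to slice $j$. Isomorphic clusters can be exchanged without affecting $w_j$. Hence $w_j(\varphi)$ depends only on $\chi_j$ and on $e=e_1+\cdots+e_q$, and we write it as $w_j(\chi_j,e)$. Let $m_j(\chi,e_j)$ be the number of admissible maps on $U_j$ with home part $\chi$ and export vector $e_j$. The contribution of the frame to \eqref{eq:sum} is then
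\begin{equation}\label{eq:product}
\sum_{e_1,\ldots,e_q}\ \prod_{j=1}^q\ \sum_{\chi}\,w_j(\chi,e)\,m_j(\chi,e_j),
\end{equation}
where $\chi$ ranges over the maps from subsets of $U_j$ to the cells of slice $j$.

\begin{lemma}\label{lem:evaluate}
Expression \eqref{eq:product} can be evaluated in $2^{O(n/\log n)}$ time and polynomial space.
\end{lemma}

\begin{proof}
There are $(n+1)^{\theta q}=2^{O(\sqrt n\log^3n)}$ tuples $(e_1,\ldots,e_q)$. We go through them one at a time and compute the $q$ factors separately. If the domain of $\chi$ is larger than slice $j$, then $w_j(\chi,e)=0$. So we need only $(nQ+1)^{4n/q}=2^{O(n/\log n)}$ maps $\chi$.

To compute $w_j(\chi,e)$, take the forest induced by the domain of $\chi$. For each type $\tau$ whose cells lie in slice $j$, add $e(\tau)$ disjoint labeled copies of $\tau$. If the resulting number of vertices differs from the size of the slice, the value is $0$. Otherwise we test all bijections onto the slice, of which there are $2^{O(n/\log n)}$.

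It remains to compute $m_j(\chi,e_j)$. It is $0$ unless the domain of $\chi$ contains all spines in $U_j$ and $\chi$ agrees with $\psi$. Assume that both hold, and let $\mathcal C$ be the set of components that remain of $T[U_j]$ after removing the domain of $\chi$. Each $C\in\mathcal C$ has no marked vertex, and so has fewer than $K$ vertices.

Introduce a variable $y_\tau$ for each type $\tau$. Consider the maps from $C$ to cells outside slice $j$ that agree with $\psi$ and satisfy the constraints of all crossing edges of $T[U_j]$ with an end in $C$. Such an edge has its other end in $C$ or in the domain of $\chi$. To each of these maps associate the product of the variables $y_\tau$ over its clusters, and let $g_C$ be the sum of these monomials. There are at most $Q^K\le\sqrt n$ maps to consider, so $g_C$ can be written down explicitly.

The choices for different components are independent. Hence $m_j(\chi,e_j)$ is the coefficient of $\prod_\tau y_\tau^{e_j(\tau)}$ in $\prod_{C\in\mathcal C}g_C$. To extract it, split $\mathcal C$ into two halves, sum over the at most $(n+1)^\theta$ ways of dividing the exponent vector between them, and recurse. This takes $(n+1)^{O(\theta\log n)}=2^{O(\sqrt n\log^2n)}$ time and polynomial space. All numbers in the computation have polynomially many bits.
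\end{proof}

The candidate frames can be listed in polynomial space. Theorem~\ref{thm:tree} now follows from \eqref{eq:frames} and Lemma~\ref{lem:evaluate}.

\section{Omitted proofs}\label{a:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:list}]
We use the reverse search of Avis and Fukuda \cite{af}. Given a tight tree $T$ and an arc $a\in T$, the other end of the edge $F(T,\{a\})$ can be found in polynomial time: shift the subtree below $a$ until a new arc becomes tight. All coordinates have polynomially many bits.

By Lemma~\ref{lem:simple}, a tight tree without inward arcs corresponds to the unique maximizer of $\xi$ on $P$. This tree $T_0$ is the tree of shortest paths from $\rho$ with respect to $\ell$. For any other tight tree $T$, let $a$ be its lowest-numbered inward arc, and define the \emph{successor} of $T$ to be the tight tree at the other end of $F(T,\{a\})$. Passing to the successor increases $\xi$, so the successor relation organizes all tight trees into a search tree rooted at $T_0$.

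The parent and the ordered list of children of a node of the search tree can be recomputed in polynomial time from its $n-1$ neighbors in $P$. So we can traverse the search tree in depth-first order while storing only the current and the previous node. The time bound follows from Lemma~\ref{lem:count}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
We solve the following task recursively. We are given an interval $I$ of positions, a set $X$ of $|I|$ vertices, and positions outside $I$ for all neighbors of $X$ that are not in $X$. We count the bijections $X\to I$ under which every edge with an end in $X$ has length at most $b$. Initially $X=V$ and $I=\{1,\ldots,n\}$.

If $|I|\le2b$, we use brute force. Otherwise let $W$ consist of $2b$ consecutive positions in the middle of $I$. We try all ways of filling $W$ with distinct vertices of $X$, and discard those that create an edge longer than $b$.

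Let $C$ be a component of the subgraph induced by the vertices of $X$ that are still unplaced. No edge can jump over $W$, so $C$ must lie on one side of $W$. As $G$ is connected, $C$ has a placed neighbor. If this neighbor lies to the left of the center of $W$, then it is at distance more than $b$ from every position to the right of $W$, so $C$ must lie on the left. In the opposite case $C$ must lie on the right.

The filling of $W$ thus determines the vertex sets of both sides. If their sizes match the two parts of $I\setminus W$, we add the product of the two recursive counts to the result. Each call tries at most $n^{2b}$ fillings and the recursion has depth $O(\log n)$, which gives the claimed time and space bounds.
\end{proof}

\end{document}
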